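\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\dd}{\mathbf{d}}

\title{Integral norms among the values of a quadratic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
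For every number field $K$, we show that a positive proportion of the polynomials $n^2+h$ take infinitely many values that are norms of algebraic integers of $K$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Little is known about which primes make up the values of an irreducible quadratic polynomial. No such polynomial has been shown to represent infinitely many primes. Iwaniec~\cite{Iw78} proved that $n^2+1$ has at most two prime factors infinitely often, and Lemke Oliver~\cite{LO} extended this to other quadratics, but these results do not say what kind of primes occur. Recently Grimmelt, Merikoski, Pandey and Pascadi~\cite{GMPP} found primes $n^2+h\leq X$ for almost all $h\leq X^{2/5}$. As $h$ grows with $X$, this does not give infinitely many primes for any fixed $h$.

A basic way to restrict the prime factors is to ask that the value be a norm. This leads to the equation
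\begin{equation}\label{eq:main}
P(t)=N_{K/\Q}(x),
\end{equation}
where $K$ is a number field and $P$ is a polynomial. When $P$ is quadratic, the \emph{rational} solutions are well understood. Heath-Brown and Skorobogatov~\cite{HBS} dealt with reducible $P$. The irreducible case was opened by Browning and Heath-Brown~\cite{BHB}, and was completed for arbitrary $K$ by Derenthal, Smeets and Wei~\cite{DSW}.

The \emph{integer} solutions are much harder to find, since there is only one free variable on the left. If $K$ is quadratic then \eqref{eq:main} is an affine quadric, for which we refer to Colliot-Th\'el\`ene and Xu~\cite{CTX}. Some polynomials of higher degree over quadratic fields are treated by Grechuk and Agbanwa~\cite{GA}. The half-dimensional sieve~\cite{Iw76} can be used when at most half of the primes have to be removed. For a Galois field of degree $d$ one must typically remove a proportion $1-1/d$ of them. To our knowledge, it has been open whether every number field $K$ admits even one irreducible quadratic $P$ for which \eqref{eq:main} has solutions with $x\in\cO_K$ for infinitely many integers $t$.

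We answer this question, and obtain a whole arithmetic progression of such polynomials.

\begin{theorem}\label{thm:norms}
Let $K$ be a number field. There are positive integers $M$ and $A$, depending only on $K$, with the following property. If $h$ is a multiple of $M$ and $-h$ is not a square, then for all large $X$,
\[
\#\big\{1\leq n\leq X:\ n^2+h\in N_{K/\Q}(\cO_K)\big\}\gg_{K,h}\frac{X}{(\log X)^{A}}.
\]
\end{theorem}

The result is unconditional. It places no restriction on the degree, the Galois group or the class group of $K$.

\subsection{Prime factors with prescribed splitting}
The values that we construct have a very simple shape.

\begin{theorem}\label{thm:primes}
Let $H/\Q$ be a finite Galois extension. There are positive integers $M$ and $A$, depending only on $H$, with the following property. If $h$ is a multiple of $M$ and $-h$ is not a square, then for all large $X$ there are $\gg_{H,h}X/(\log X)^A$ integers $1\leq n\leq X$ such that
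\[
n^2+h=s^2p_1p_2p_3p_4 .
\]
Here $s$ divides $M$, the integer $s^2$ lies in $N_{H/\Q}(\cO_H)$, and the $p_i$ are primes exceeding $n^{1/1000}$ that split completely in $H$.
\end{theorem}

Here are two examples.

\begin{corollary}\label{cor:examples}
Let $q$ be a positive integer. There is an integer $M\geq 1$ such that, for every positive multiple $h$ of $M$, each of the following holds for infinitely many $n$:
\begin{itemize}
\item[(I)] every prime factor of $n^2+h$ either divides $M$ or is congruent to $1$ modulo $q$;
\item[(II)] $n^2+h$ is represented by all of the forms $x^2+y^2,\ x^2+2y^2,\ \dots,\ x^2+qy^2$.
\end{itemize}
\end{corollary}

To see this, let $H$ be the compositum of $\Q(e^{2\pi i/q})$ and the ring class fields of $\Z[\sqrt{-j}]$ for $j\leq q$. A large prime that splits completely in $H$ is $1$ modulo $q$, and it is represented by each $x^2+jy^2$ by~\cite[Th.~9.4]{Cox}. The values of each of these forms include the squares and are closed under multiplication.

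\subsection{General quadratic polynomials}
If a fixed denominator is allowed, the condition on $h$ disappears.

\begin{corollary}\label{cor:Sint}
Let $K$ be a number field and let $P\in\Z[t]$ be an irreducible quadratic polynomial. Assume that $P$ is monic or that $[K:\Q]$ is odd. Then there is an integer $m\geq1$ such that \eqref{eq:main} is soluble with $x\in m^{-1}\cO_K$ for infinitely many $t\in m^{-1}\Z$. For monic $P$, the integer $m$ depends only on $K$.
\end{corollary}

We do not prove that $n^2+1$ itself is a norm for infinitely many \emph{integers} $n$, nor an integral Hasse principle for \eqref{eq:main}. The modulus $M$ is an essential feature of our argument.

\subsection{Passing to a quadric surface}
We do not sieve the values of the polynomial. We work instead on the affine quadric of binary forms
\[
Q(x,y)=ax^2+2bxy+cy^2,\qquad b^2-ac=D.
\]
For any integers $\sigma,\sigma'$, such a form satisfies
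\begin{equation}\label{eq:identity}
Q(1,\sigma)\,Q(1,\sigma')=\big(a+b(\sigma+\sigma')+c\sigma\sigma'\big)^2-D(\sigma-\sigma')^2 .
\end{equation}
Thus \emph{any} two of the numbers $Q(1,\sigma_1),\dots,Q(1,\sigma_k)$ multiply to a value of one of finitely many quadratic polynomials. We run the sieve of Maynard~\cite{May} and Tao on the quadric, and make two of these numbers into products of completely split primes. A theorem of Browning and Matthiesen~\cite{BM} lets us choose the $\sigma_i$ so that their differences are norms up to sign. Then all of the finitely many polynomials can be rescaled to a single one.

The use of a tuple in which every pair yields a solution goes back to Heath-Brown~\cite{HB}. It was combined with a sieve for small gaps by Goldston, Graham, Pintz and Y{\i}ld{\i}r{\i}m~\cite{GGPY}. Chebotarev conditions were introduced into Maynard's sieve by Thorner~\cite{Th}. In our setting the Bombieri--Vinogradov theorem is replaced by the equidistribution of roots of quadratic congruences. We prove the form of this that we need by the methods of Hooley~\cite{Hoo} and of Duke, Friedlander and Iwaniec~\cite{DFI}.

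\begin{notation}
We write $e(x)=e^{2\pi ix}$, and $\tau$ for the divisor function. The letters $p$ and $\ell$ denote primes. In a fraction with denominator $m$, the symbol $\overline{x}$ is an inverse of $x$ modulo $m$. Throughout, $D$ is a fixed integer that is not a square, $\chi$ is the Kronecker symbol $(4D/\cdot)$, and $\rho(a)$ is the number of solutions of $\nu^2\equiv D \pmod a$. We put
\[
V=\{(a,b,c)\in\Z^3:\ b^2-ac=D\}
\]
and identify $(a,b,c)$ with the form $Q$ above. Implied constants may depend on $D$ and on the fields and smooth functions that have been fixed. They never depend on the modulus $q$, the frequency $t$ or the function $\psi$ below.
\end{notation}

\section{Sieve preliminaries}

We first record the two deep results that we quote. The following is a case of~\cite[Th.~1.3]{BM}.

\begin{theorem}[Browning--Matthiesen]\label{thm:BM}
Let $H$ be a number field of degree at least $2$. Let $f_1,\dots,f_m$ be pairwise non-proportional linear forms over $\Q$ in at least two variables $\mathbf u$. Then the system
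\[
0\neq N_{H/\Q}(x_i)=f_i(\mathbf u)\qquad(1\leq i\leq m)
\]
satisfies the Hasse principle.
\end{theorem}

\begin{lemma}\label{lem:shifts}
Let $H$ be a number field of degree $r\geq 2$ and let $k\geq2$. There are distinct integers $u_1,\dots,u_k$ such that $u_i-u_j\in N_{H/\Q}(\cO_H)$ whenever $i<j$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:BM} to the forms $u_i-u_j$ with $i<j$. Over any completion of $\Q$, an $r$-th power is a norm. Over $\R$ we take $u_i=-i$. Over $\Q_p$ we take $u_i=p^{rei}$ with $e$ large, so that $u_i-u_j=p^{rei}(1-p^{re(j-i)})$ is an $r$-th power. Hence there is a rational solution. To clear denominators, multiply the $x_{ij}$ by a suitable positive integer and the $u_i$ by its $r$-th power.
\end{proof}

For a function $G$ supported on the simplex $\{\mathbf y\in[0,1]^k:\sum y_i\leq1\}$, put
\[
I(G)=\int G^2\,d\mathbf y,\qquad J_i(G)=\int\Big(\int G\,dy_i\Big)^2\prod_{j\neq i}dy_j .
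\]

\begin{theorem}[Maynard]\label{thm:May}
For all large $k$ there is a smooth function $G\geq0$, with compact support in the interior of the simplex, such that
\[
\sum_{i=1}^kJ_i(G)>(\log k-2\log\log k-2)\,I(G).
\]
\end{theorem}

This is~\cite[Prop.~4.3]{May}. We may take $G$ non-negative and smooth because passing to $|G|$ does not decrease $J_i$, and because $I$ and $J_i$ are continuous on $L^2$.

The next lemma evaluates the main terms of the sieve by the Fourier method of~\cite[\S4]{Poly}. Let $W$ be a positive multiple of $4D$, and put
\[
Z_p(s)=(1-p^{-s})^{-1}(1-\chi(p)p^{-s})^{-1},\qquad Z(s)=\prod_{p\nmid W}Z_p(s).
\]
Since $D$ is not a square, $Z$ has a simple pole at $s=1$. We denote its residue by $\mathfrak r>0$. Given a real function $F\in C_c^\infty(\R^m)$ and a large $Y$, define
\begin{equation}\label{eq:lambda}
\lambda(\dd)=\mu(d_1)\cdots\mu(d_m)\,F\Big(\frac{\log d_1}{\log Y},\dots,\frac{\log d_m}{\log Y}\Big)
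\end{equation}
if all $d_j$ are coprime to $W$, and $\lambda(\dd)=0$ otherwise.

\begin{lemma}\label{lem:sieve}
Let $N\leq Y^{O(1)}$ be a positive integer. For each $p\nmid W$ let $\cJ_p$ be a random subset of $\{1,\dots,m\}$. Assume that
\[
\Pr(j\in\cJ_p)=\frac{1+\chi(p)}{p}+O(p^{-2})\quad\text{for all } j,
\qquad
\Pr(\#\cJ_p\geq2)\ll p^{-2}\quad\text{if } p\nmid N.
\]
Put $\beta(\dd,\dd')=\prod_p\Pr\big(j\in\cJ_p\text{ for all $j$ with }p\mid d_jd_j'\big)$. Then, as $Y\to\infty$,
\[
\sum_{\dd,\dd'}\lambda(\dd)\lambda(\dd')\beta(\dd,\dd')
=\frac{1}{(\mathfrak r\log Y)^{m}}\Big(\mathfrak S\int_{[0,\infty)^m}(\partial_1\cdots\partial_mF)^2+o(1)\Big),
\]
where $\mathfrak S=\prod_{p\nmid W}\Pr(\cJ_p=\emptyset)Z_p(1)^m$. The term $o(1)$ depends only on $D,W,F$ and the implied constants in the hypotheses.
\end{lemma}

\begin{proof}
Write $F(\mathbf y)=\int f(\boldsymbol\xi)\exp(-\sum_j(1+i\xi_j)y_j)\,d\boldsymbol\xi$, where $f$ is a Schwartz function. Put $z_j=(1+i\xi_j)/\log Y$ and $z_j'=(1+i\xi'_j)/\log Y$. The sum equals
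\[
\iint f(\boldsymbol\xi)f(\boldsymbol\xi')\prod_{p\nmid W}K_p\,d\boldsymbol\xi\,d\boldsymbol\xi',
\qquad K_p=\mathbb E\prod_{j\in\cJ_p}(1-p^{-z_j})(1-p^{-z_j'}).
\]
We have $K_p=1+O(p^{-1-1/\log Y})$, so the product is $\ll(\log Y)^{O(1)}$. We may therefore restrict to $|\boldsymbol\xi|,|\boldsymbol\xi'|\leq(\log Y)^{1/4}$. Let
\[
E_p=K_p\prod_{j=1}^m\frac{Z_p(1+z_j)Z_p(1+z_j')}{Z_p(1+z_j+z_j')},
\]
viewed as a function of $z_j,z'_j$ with non-negative real parts. If $p\nmid N$ then the terms of order $1/p$ cancel, so $E_p=1+O(p^{-2})$ and $\nabla E_p\ll p^{-2}\log p$. If $p\mid N$ then $E_p=1+O(1/p)$ and $\nabla E_p\ll p^{-1}\log p$. Moreover,
\[
\sum_{p\mid N}\frac{\log p}{p}\ll\log\log Y,\qquad \prod_{p\mid N}\Big(1+\frac1p\Big)\ll\log\log Y .
\]
At the origin $\prod_pE_p$ equals $\mathfrak S$, which is $\ll(\log\log Y)^{O(1)}$. In our range it therefore equals $\mathfrak S+O((\log Y)^{-1/2})$. Using $Z(1+z)=\mathfrak rz^{-1}(1+O(|z|))$, we obtain
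\[
\prod_{p\nmid W}K_p=\frac{\mathfrak S+O((\log Y)^{-1/2})}{(\mathfrak r\log Y)^m}\prod_{j=1}^m\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'}.
\]
Now extend the integration to all $\boldsymbol\xi,\boldsymbol\xi'$. The integral of the last product against $f(\boldsymbol\xi)f(\boldsymbol\xi')$ is $\int_{[0,\infty)^m}(\partial_1\cdots\partial_mF)^2$, as one sees by differentiating the formula for $F$.
\end{proof}

The remaining lemmas provide a level of distribution on $V$. Let $q\geq1$, and let $\psi:(\Z/q\Z)^3\to\mathbb C$ satisfy $|\psi|\leq1$. For $a\geq1$ and $t\in\Z$ put
\[
S_t(a)=\sum_{\substack{b \bmod aq\\ b^2\equiv D \bmod a}}\psi\Big(a,b,\frac{b^2-D}{a}\Big)\,e\Big(\frac{tb}{aq}\Big).
\]
Let $\mathcal G$ be a set of representatives for the finitely many $\SL(\Z)$-classes of forms in $V$ that take positive values.

\begin{lemma}\label{lem:weyl}
Let $T\geq1$. For $t\neq0$ we have
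\begin{equation}\label{eq:weyl}
\sum_{a\leq T}S_t(a)\ll q^2|t|\,T^{29/30}.
\end{equation}
Furthermore, there are constants $\kappa_g$, depending only on $g\in\mathcal G$, such that
\begin{equation}\label{eq:zero}
\frac1q\sum_{a\leq T}S_0(a)=T\sum_{g\in\mathcal G}\frac{\kappa_g}{\#\SL(\Z/q\Z)}\sum_{\gamma\in\SL(\Z/q\Z)}\psi(g\circ\gamma)+O(q^2T^{1/2}\log 2T).
\end{equation}
\end{lemma}

\begin{proof}
The proper automorphs of $g\in\mathcal G$ act freely on $\{u\in\R^2:g(u)>0\}$. As $D$ is not a square, this action has a fundamental domain $\cF_g$ which is a half-open sector, and on which $g(u)\asymp|u|^2$. The region $\cF_g(T)=\{u\in\cF_g:g(u)\leq T\}$ meets each horizontal line in $O(1)$ intervals.

Let $\gamma\in\SL(\Z)$ have columns $u=(x,y)$ and $v=(x',y')$. Then
\[
g\circ\gamma=(g(u),g(u,v),g(v)),
\]
where $g(u,v)$ is the bilinear form with $g(u,u)=g(u)$. Replacing $v$ by $v+qu$ adds $aq$ to the middle coefficient. So the pairs $(a,\,b\bmod aq)$ in our sums correspond bijectively to the following data: a form $g\in\mathcal G$, a primitive vector $u\in\cF_g(T)$, and one of the $q$ classes modulo $\Z qu$ of vectors $v$ with $xy'-x'y=1$.

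These $q$ vectors $v$ reduce to all the solutions of $xy'-x'y\equiv1\pmod q$. By M\"obius inversion, each of the $U$ unimodular residue classes modulo $q$ contains
\[
\frac{6}{\pi^2}\,\mathrm{area}(\cF_g(1))\,\frac TU+O(T^{1/2}\log2T)
\]
primitive vectors of $\cF_g(T)$. This proves \eqref{eq:zero}.

Now let $t\neq0$. The terms with $y=0$ contribute $O(q)$. For $y\neq0$ we have $yv=y'u-(1,0)$, whence
\[
\frac ba=\frac{g(u,v)}{g(u)}=\frac{y'}{y}+O\Big(\frac1{|y||u|}\Big).
\]
We may thus replace $e(tb/aq)$ by $e(ty'/qy)$, at a total cost of $O(|t|\log^22T)$. The class of $v$ is specified by $y'$ modulo $qy$, subject to $xy'\equiv1\pmod y$.

Write $y=y_1y_2$, where $y_1\geq1$ is composed of primes dividing $q$ and $(y_2,q)=1$. The number of $y\ll T^{1/2}$ with $y_1>T^{1/15}$ is
\[
\ll T^{1/2-1/30}\prod_{p\mid q}(1-p^{-1/2})^{-1}\ll qT^{1/2-1/30}.
\]
Each of them contributes $O(qT^{1/2})$, which is acceptable.

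Fix any other $y$, and fix $x$ and $y'$ modulo $qy_1$. This determines $x'=(xy'-1)/y$ modulo $q$, and hence $\psi(g\circ\gamma)$. It also determines $y'$ modulo $qy$ in terms of $x$, since $xy'\equiv 1\pmod{y_2}$. Up to a constant factor of modulus at most one, we are left with
\[
\sum_x e\big(t\,\overline{qy_1x}/y_2\big).
\]
Here $x$ is coprime to $y_2$, lies in a progression modulo $qy_1$, and runs over $O(1)$ intervals of length $O(T^{1/2})$. By completion and Weil's bound for Kloosterman sums, this is
\[
\ll_\varepsilon\Big(1+\frac{T^{1/2}}{|y_2|}\Big)|y_2|^{1/2+\varepsilon}(t,y_2)^{1/2}\ll|t|\,T^{1/2+\varepsilon}|y_2|^{-1/2}.
\]
Summing over the $(qy_1)^2$ pairs of residues, over $y_1\leq T^{1/15}$ and over $y_2\ll T^{1/2}$ gives $O(q^2|t|T^{19/20+\varepsilon})$. This proves \eqref{eq:weyl}.
\end{proof}

Given a Galois number field $H$ and a large $X$, let $\cP$ be the set of products $\ell p$ of two primes that split completely in $H(\sqrt D)$ and satisfy
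\[
X^{1/500}<\ell\leq X^{1/250},\qquad p>X^{1/2}.
\]
Using such products in place of primes gives us a bilinear structure, and with it a power saving.

\begin{lemma}\label{lem:bilinear}
For $q\leq X^{1/500}$, $T\ll X$ and $t\neq0$ we have
\[
\sum_{a\in\cP,\ a\leq T}S_t(a)\ll q^4|t|\,X^{1-1/1500}.
\]
\end{lemma}

\begin{proof}
Put $U(t;a)=\sum_{\nu^2\equiv D\bmod a}e(t\nu/a)$. Every $a\in\cP$ is coprime to $q$. By the Chinese remainder theorem, $S_t(a)$ is the product of $U(t\overline q;a)$ and a function of $a$ modulo $q$ that is bounded by $q$. Also
\[
U(t\overline q;\ell m)=U(t\,\overline{qm};\ell)\,U(t\,\overline{q\ell};m)\qquad\text{when }(\ell,m)=(\ell m,q)=1.
\]
Fix the classes of $\ell$ and $p$ modulo $q$, and a dyadic range $L<\ell\leq2L$. Our sum is then at most $O(q^3\log X)$ times the largest modulus of a sum
\[
B=\sum_{\substack{m\leq T/L\\(m,q)=1}}\beta_m\sum_{\nu^2\equiv D\bmod m}\ \sum_{\substack{L<\ell\leq2L\\ \ell m\leq T,\ \ell\nmid m}}\alpha_\ell\,U(t\,\overline{qm};\ell)\,e\Big(\frac{t\,\overline{q\ell}\,\nu}{m}\Big).
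\]
Here $X^{1/500}\leq L\leq X^{1/250}$ and $|\alpha_\ell|,|\beta_m|\leq1$, and $\alpha$ is supported on primes not dividing $2Dq$.

By \eqref{eq:zero} with $q=1$, there are $O(X/L)$ pairs $(m,\nu)$. We apply Cauchy's inequality in these pairs and expand the square. The terms with $\ell_1=\ell_2$ contribute $O(X)$. For $\ell_1\neq\ell_2$, put $q'=q\ell_1\ell_2$ and $t'=t(\ell_2-\ell_1)$. The corresponding term is, up to a bounded factor,
\[
\sum_{\substack{m\leq T/\max(\ell_1,\ell_2)\\(m,q')=1}}\eta(m)\sum_{\nu^2\equiv D\bmod m}e\Big(\frac{t'\,\overline{q'}\,\nu}{m}\Big),
\]
where $\eta$ has period $q'$ and $|\eta|\leq1$. Choose $b\equiv\nu\pmod m$ with $q'\mid b$. The exponential then equals $e(t'b/mq')$. So this is a sum of the form \eqref{eq:weyl} with modulus $q'$, where $\psi(a,b,c)=\eta(a)$ if $(a,q')=1$ and $q'\mid b$, and $\psi=0$ otherwise. It is therefore $O(q^2|t|L^5X^{29/30})$. Since $L^7\leq X^{1/30}$, we get
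\[
|B|^2\ll\frac XL\big(X+q^2|t|L^7X^{29/30}\big)\ll q^2|t|X^{2-1/500}.
\]
The lemma follows.
\end{proof}

For $\Psi\in C_c^\infty((0,\infty)^3)$, define
\[
w_\Psi(x)=\frac1x\int\Psi(x,y,y^2/x)\,dy .
\]

\begin{lemma}\label{lem:poisson}
Let $\mathcal A$ be either $\mathbb N$ or $\cP$, and let $q\leq X^{1/500}$. Then
\[
\sum_{\substack{Q=(a,b,c)\in V\\a\in\mathcal A}}\Psi(Q/X)\psi(Q)=\frac1q\sum_{a\in\mathcal A}w_\Psi(a/X)S_0(a)+O(q^5X^{1-1/1500}).
\]
\end{lemma}

\begin{proof}
Put $\Omega(x,\xi)=\int\Psi\big(x,y,(y^2-D/X^2)/x\big)e(-\xi y)\,dy$. Poisson summation over $b$ in each class modulo $aq$ turns the left side into
\[
\frac1q\sum_{t\in\Z}\sum_{a\in\mathcal A}\frac Xa\,\Omega\Big(\frac aX,\frac{tX}{aq}\Big)S_t(a).
\]
We have $x^{-1}\Omega(x,0)=w_\Psi(x)+O(X^{-2})$, so $t=0$ gives the main term. For $t\neq0$, the coefficient of $S_t(a)$ is supported on $a\asymp X$. Its size and its total variation in $a$ are $O((1+|t|/q)^{-3})$. By partial summation, together with \eqref{eq:weyl} or Lemma~\ref{lem:bilinear}, these terms contribute
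\[
\ll q^{3}X^{1-1/1500}\sum_{t\neq0}|t|(1+|t|/q)^{-3}\ll q^5X^{1-1/1500}.\qedhere
\]
\end{proof}

\section{The proof of Theorems~\ref{thm:norms} and~\ref{thm:primes}}

Both theorems will be deduced from the following statement about the quadric $V$. It is important that $k$ does not depend on $D$.

\begin{proposition}\label{prop:main}
Let $H/\Q$ be Galois of degree $r$. There are positive integers $k$ and $A$, depending only on $r$, with the following property. Let $R$ be a positive multiple of $4$ and of every prime up to $k^2$. Let $\sigma_1,\dots,\sigma_k$ be distinct non-negative multiples of $R$, such that every prime dividing a difference $\sigma_i-\sigma_j$ with $i\neq j$ divides $R$. Then for every non-square $D$ and all large $X$, there are $\gg X/(\log X)^A$ forms $Q\in V\cap[X,3X]^3$ such that $Q(1,\sigma_i)\in\cP$ for at least two indices $i$.
\end{proposition}

\begin{proof}
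Put $\theta=10^{-5}$, $Y=X^\theta$ and $W=|D|R$. By Theorem~\ref{thm:May}, if $k$ is large in terms of $r$ then we can fix $G$ with
\begin{equation}\label{eq:G}
\sum_{i=1}^kJ_i(G)>\frac{6r^2}{\theta}I(G).
\end{equation}
Choose $F\in C_c^\infty(\R^k)$ such that, for $\mathbf y\in[0,\infty)^k$, the value $F(\mathbf y)$ is the integral of $G$ over $\prod_j[y_j,\infty)$. Define $\lambda$ by \eqref{eq:lambda}. It is supported on $d_1\cdots d_k\leq Y$.

Write $Q_j=Q(1,\sigma_j)$. Let $\psi_W$ be the indicator function of the class $(1,0,-D)$ modulo $W$. Fix a smooth $\Phi\geq0$ supported in $[1,3]^3$ with $\Phi(2,2,2)>0$, and put $\mathfrak I=\int w_\Phi>0$. Our weights are
\[
\omega(Q)=\Phi(Q/X)\,\psi_W(Q)\Big(\sum_{d_j\mid Q_j\ \forall j}\lambda(\dd)\Big)^2 .
\]
We shall compare the sums
\[
\Sigma_0=\sum_{Q\in V}\omega(Q),\qquad \Sigma_i=\sum_{Q\in V,\ Q_i\in\cP}\omega(Q)\qquad(1\leq i\leq k)
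\]
with the quantity
\[
\mathfrak M=\frac{\mathfrak I\,X\,\mathfrak r^{1-k}}{W\phi(W)(\log Y)^k}.
\]
In each sum we expand the square. For a given pair $\dd,\dd'$ we apply Lemma~\ref{lem:poisson} with $q$ equal to $W$ times the product of the primes dividing $\prod_jd_jd_j'$. Thus $q\leq WY^2$. There are $O(Y^3)$ pairs, so the total error is $O(Y^{13}X^{1-1/1500})=o(\mathfrak M)$.

\medskip
\noindent\emph{The sum $\Sigma_0$.}
Here $\psi$ is $\psi_W$ times the indicator function of the conditions $[d_j,d_j']\mid Q_j$. We evaluate the main term by \eqref{eq:zero} and partial summation. The resulting errors are again negligible. The average over $\SL(\Z/q\Z)$ factors into an average modulo $W$ and averages modulo the remaining primes.

Let $p\nmid W$. The points $(1:\sigma_j)$ of $\mathbb P^1(\mathbb F_p)$ are distinct, and each $g\in\mathcal G$ has $1+\chi(p)$ zeros on this line. For a uniformly random $\gamma\in\SL(\mathbb F_p)$, let $\cJ_p$ be the set of $j$ with $(g\circ\gamma)(1,\sigma_j)=0$. The action of $\SL(\mathbb F_p)$ on the line is $2$-transitive. Hence a given set of one, two, or more than two indices is contained in $\cJ_p$ with probability
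\[
\frac{1+\chi(p)}{p+1},\qquad \frac{1+\chi(p)}{p(p+1)},\qquad 0
\]
respectively. None of this depends on $g$. It follows that
\[
\Sigma_0=\kappa\,\mathfrak I\,X\sum_{\dd,\dd'}\lambda(\dd)\lambda(\dd')\beta(\dd,\dd')+o(\mathfrak M),
\]
where $\kappa$ is the coefficient of $T$ in \eqref{eq:zero} for $q=W$ and $\psi=\psi_W$.

For this $\psi$, the sum $S_0(a)$ is $\rho(a)$ if $a\equiv1\pmod W$ and is zero otherwise. We have $\rho(p^j)=1+\chi(p)$ for $p\nmid W$ and $j\geq1$. Therefore
\[
\sum_{a\equiv1\bmod W}\frac{\rho(a)}{a^s}=\frac1{\phi(W)}\sum_{\xi\bmod W}\frac{L(s,\xi)L(s,\xi\chi)}{L(2s,\xi^2)} .
\]
Exactly two characters $\xi$ give a pole at $s=1$, namely the principal one and the one induced by $\chi$. Comparing residues, we find
\[
\kappa=\frac{2\mathfrak r}{W\phi(W)}\prod_{p\nmid W}(1-p^{-2})\leq\frac{2\mathfrak r}{W\phi(W)}.
\]
Now apply Lemma~\ref{lem:sieve} with $m=k$ and $N=1$. Every $p\nmid W$ exceeds $k^2$, and the factor of $\mathfrak S$ at $p$ is $1+O(k^2/p^2)$ with an absolute implied constant. So $\mathfrak S\leq2$ once $k$ exceeds an absolute constant. Since $\partial_1\cdots\partial_kF=\pm G$ on $[0,\infty)^k$, we obtain
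\begin{equation}\label{eq:S0}
\Sigma_0\leq(4I(G)+o(1))\,\mathfrak M.
\end{equation}

\medskip
\noindent\emph{The sums $\Sigma_i$.}
Replace $Q(x,y)$ by $Q(x,y+\sigma_ix)$. On coefficients this is the bijection
\[
(a,b,c)\longmapsto(a+2b\sigma_i+c\sigma_i^2,\ b+c\sigma_i,\ c)
\]
of $V$. It preserves the class $(1,0,-D)$ modulo $W$, because $W\mid D\sigma_i$. In the new coordinates, $Q_i$ is the leading coefficient $a$, and $Q_j$ is the value at $(1,\sigma_j-\sigma_i)$.

The weight $\Phi$ becomes a function $\Phi_i\in C_c^\infty((0,\infty)^3)$, as $\sigma_i\geq0$. We have $\int w_{\Phi_i}=\mathfrak I$. Indeed,
\[
\int w_\Psi=2\iint_{u,v>0}\Psi(u^2,uv,v^2)\,du\,dv,
\]
and our substitution acts by $(u,v)\mapsto(u+\sigma_iv,v)$.

If $a\in\cP$ then its prime factors exceed $Y$, so only $d_i=d_i'=1$ occurs. Also $(a,q)=1$ and $\rho(a)=4$. For $p\nmid Wa$, take $b$ uniformly at random modulo $p$ and put $c=(b^2-D)/a$. Let $\cJ_p$ be the set of $j\neq i$ with $p\mid Q_j$. Primes dividing $a$ do not occur in the sum; for them we use the same definition with $1$ in place of $a$. Let $\beta_a$ be the resulting function of Lemma~\ref{lem:sieve}. By Lemma~\ref{lem:poisson} and the Chinese remainder theorem,
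\begin{equation}\label{eq:Si}
\Sigma_i=\frac4W\sum_{\substack{a\in\cP\\a\equiv1\bmod W}}w_{\Phi_i}(a/X)\sum_{\substack{\dd,\dd'\\d_i=d_i'=1}}\lambda(\dd)\lambda(\dd')\beta_a(\dd,\dd')+o(\mathfrak M).
\end{equation}

To check the hypotheses of Lemma~\ref{lem:sieve}, we use the identity
\[
aQ(1,\sigma)=(a+\sigma b)^2-D\sigma^2 .
\]
With $\sigma=\sigma_j-\sigma_i$, it gives $\Pr(j\in\cJ_p)=(1+\chi(p))/p$. Suppose that $p\nmid Wa$ divides both $Q(1,\sigma)$ and $Q(1,\sigma')$, for two distinct such differences. Then $a+\sigma b\equiv\pm\sigma\sqrt D$ and $a+\sigma'b\equiv\pm\sigma'\sqrt D$ modulo $p$. The signs are opposite, since $p\nmid a(\sigma-\sigma')$. Eliminating $b$ shows that
\[
p\mid a^2(\sigma-\sigma')^2-4D\sigma^2\sigma'^2 .
\]
This integer is non-zero because $D$ is not a square. Let $N$ be $a$ times the absolute value of the product of these integers over all pairs $\sigma,\sigma'$. Then $N\leq Y^{O(1)}$, and $\#\cJ_p\leq1$ for $p\nmid N$.

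So Lemma~\ref{lem:sieve} applies uniformly in $a$, with $m=k-1$ and with $F$ restricted to $y_i=0$. The integral in that lemma is $J_i(G)>0$. By the union bound,
\[
\mathfrak S\geq\prod_{p\nmid W}\Big(1-\frac{(k-1)(1+\chi(p))}{p}\Big)Z_p(1)^{k-1}=\prod_{p\nmid W}\big(1+O(k^2/p^2)\big)\geq\frac12
\]
once $k$ exceeds an absolute constant. Hence the inner sum in \eqref{eq:Si} is at least
\[
(\tfrac12+o(1))J_i(G)(\mathfrak r\log Y)^{1-k}.
\]

It remains to count the integers $a=\ell p$. By Chebotarev's theorem, the sum of $1/\ell$ over the primes $\ell$ allowed in $\cP$ is at least $(\log2)/(2r)+o(1)$. The field $H(e^{2\pi i/W})$ contains $\sqrt D$ and has degree at most $r\phi(W)$. Given $\ell$, consider the primes $p$ whose Frobenius class in this field is inverse to that of $\ell$. They split completely in $H(\sqrt D)$ and satisfy $\ell p\equiv1\pmod W$. Their density is at least $1/(r\phi(W))$. Only finitely many classes are involved, and $p\asymp X/\ell$, so Chebotarev's theorem applies uniformly in $\ell$. It gives
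\[
\sum_{\substack{a\in\cP\\a\equiv1\bmod W}}w_{\Phi_i}(a/X)\geq\Big(\frac{\log2}{2r^2}+o(1)\Big)\frac{\mathfrak I\,X}{\phi(W)\log X}.
\]
As $\log Y=\theta\log X$, we conclude that
\begin{equation}\label{eq:Sifinal}
\Sigma_i\geq\Big(\frac{\theta\log2}{r^2}J_i(G)+o(1)\Big)\mathfrak M.
\end{equation}

\medskip
\noindent\emph{Conclusion.}
Since $6\log2>4$, the estimates \eqref{eq:G}, \eqref{eq:S0} and \eqref{eq:Sifinal} give
\[
\sum_{Q\in V}\omega(Q)\big(\#\{i:Q_i\in\cP\}-1\big)\gg\frac{X}{(\log X)^k}.
\]
Only forms with at least two values $Q_i\in\cP$ make a positive contribution, and each contributes at most $k\omega(Q)$.

We have $\omega(Q)^2\ll\sum_j\tau(Q_j)^{4k}$. On the support of $\omega$, each $Q_j$ is coprime to $W$ and of order $X$. The change of variables above shows that $O(\rho(a))=O(\tau(a))$ of these forms have $Q_j=a$. Thus
\[
\sum_{Q\in V}\omega(Q)^2\ll\sum_{a\ll X}\tau(a)^{4k+1}\ll X(\log X)^{2^{4k+1}}.
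\]
Cauchy's inequality now proves the proposition with $A=2k+2^{4k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Enlarging $H$ if necessary, we may assume that $r=[H:\Q]\geq2$. Take $k$ from Proposition~\ref{prop:main} and $u_1,\dots,u_k$ from Lemma~\ref{lem:shifts}. Put
\[
R=4\,(k^2)!\prod_{i<j}|u_i-u_j|,\qquad \sigma_i=R^r\big(u_i-\min_ju_j\big).
\]
These satisfy the hypotheses of the proposition. Each $\delta_{ij}=|\sigma_i-\sigma_j|$ with $i<j$ is, up to sign, a norm from $\cO_H$. Define
\[
S=\prod_{i<j}\delta_{ij}^{\,r},\qquad M=S^2 .
\]
The integer $s_{ij}=S/\delta_{ij}$ is $\delta_{ij}^{\,r-1}$ times an $r$-th power. Hence $s_{ij}^2\in N_{H/\Q}(\cO_H)$, and $s_{ij}\mid M$. All of these choices depend only on $H$.

Let $h$ be as in the theorem, and put $D=-h/M$. This is an integer and is not a square. Let $Q=(a,b,c)$ be a form given by Proposition~\ref{prop:main}, with $Q_i,Q_j\in\cP$ and $i<j$. Set
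\[
n=s_{ij}\big(a+b(\sigma_i+\sigma_j)+c\sigma_i\sigma_j\big).
\]
Then $X\leq n\ll X$. Multiplying \eqref{eq:identity} by $s_{ij}^2$ gives
\[
n^2+h=s_{ij}^2\,Q_iQ_j .
\]
The product $Q_iQ_j$ consists of four primes that split completely in $H$. They exceed $X^{1/500}$, which is larger than $n^{1/1000}$ for large $X$.

Finally, $n$ and the pair $(i,j)$ determine $Q_iQ_j$, and so leave at most $16$ choices for $Q_i$. The three numbers $Q_i$, $Q_j$ and $n/s_{ij}$ determine $Q$, because $(1,\sigma_i)$ and $(1,\sigma_j)$ are linearly independent. So each $n$ arises from $O(1)$ forms. Rescaling $X$ by a constant factor completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norms}]
Apply Theorem~\ref{thm:primes} with a Galois field $H$ containing the narrow Hilbert class field of $K$. If $p$ splits completely in $H$, then any prime of $K$ above $p$ has degree one and has a totally positive generator. The norm of this generator is $p$. Also $s^2\in N_{H/\Q}(\cO_H)\subset N_{K/\Q}(\cO_K)$. Hence $s^2p_1p_2p_3p_4\in N_{K/\Q}(\cO_K)$.
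\end{proof}

\section{The proof of Corollary~\ref{cor:Sint}}

Let $d=[K:\Q]$, and write $P(t)=c_0\big((t+c_1)^2+c_2\big)$ with $c_0,c_1,c_2\in\Q$. Since $P$ is irreducible, $-c_2$ is not a square. Put $\alpha=1$ if $P$ is monic, and $\alpha=c_0^{(1-d)/2}$ otherwise, in which case $d$ is odd. In both cases $c_0=N_{K/\Q}(c_0)\alpha^2$.

Let $M$ be as in Theorem~\ref{thm:norms}. Choose a positive integer $f$ such that $h=f^{2d}\alpha^2c_2$ lies in $M\Z$. Then $-h$ is not a square. So there are infinitely many $n\in\Z$ for which $n^2+h=N_{K/\Q}(x)$ is soluble with $x\in\cO_K$. For $t=n/(\alpha f^d)-c_1$ we obtain
\[
P(t)=N_{K/\Q}(c_0)\,\frac{n^2+h}{f^{2d}}=N_{K/\Q}\Big(\frac{c_0x}{f^2}\Big).
\]
The denominators of $t$ and of $c_0x/f^2$ are bounded independently of $n$.

If $P$ is monic then $2c_1$ and $4c_2$ are integers. We may then take $f=2M$ and $m=f^{2d}$, which depend only on $K$. \qed

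\end{document}
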